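\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}

\begin{document}
\title[Number variance for a generic lattice]{On the number variance for the values of a norm on a generic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Berry's conjecture on the number variance for the values of any smooth, positively curved norm on almost every lattice in $\R^d$, $d\geq2$. The variance is Poissonian at all scales below the saturation scale, and is given by the diagonal sum over periodic orbits above it.
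\end{abstract}

\maketitle

\section{Introduction}
Let $d\geq2$ and let $H$ be a norm on $\R^d$ whose unit ball $\Omega$ has a smooth boundary of positive Gaussian curvature. Given a lattice $\Lambda\subset\R^d$ of covolume $D$, put
$$W(t)=\frac{\vol(\Omega)}{D}t^d,\qquad R(t)=\#\{v\in\Lambda:H(v)\leq t\}-W(t).$$
The numbers $E_v=W(H(v))$, $v\in\Lambda$, have mean density one, and we study their \emph{number variance}
$$\Sigma^2(L,N)=\frac1N\int_N^{2N}\big(\#\{v\in\Lambda:E<E_v\leq E+L\}-L\big)^2dE.$$

This is the standard model for the spectrum of a quantum integrable system, with $H$ the Hamiltonian as a function of the actions. For the Euclidean norm, the $E_v$ are the normalized Laplace eigenvalues of a flat torus. Berry and Tabor \cite{BT} conjectured that such a spectrum generically behaves like a Poisson process at the scale of the mean spacing. Since $E_v=E_{-v}$, this predicts that $\Sigma^2(L,N)\to2L$ for fixed $L$. Following the experiments of \cite{CCG}, Berry \cite{Be} predicted that the Poisson variance persists for growing $L$ up to the scale $N^{1-1/d}$, where it saturates and is described by a sum over periodic orbits. (He worked with the spectral rigidity, which is an integral transform of $\Sigma^2$.) In the plane, the same problem was formulated in terms of lattice points in thin annuli by Bleher and Lebowitz \cite{BL1}.

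For fixed $L$ the question is equivalent to that of the pair correlation, which is known to be Poissonian for almost every flat torus by work of Sarnak \cite{Sa} and VanderKam \cite{V1,V2}. There are also results under explicit Diophantine conditions for two dimensional tori \cite{EMM,LMW}, tori with a flux \cite{Ma} and three dimensional boxes \cite{KMW}. Growing windows have been studied mainly for $d=2$. There, \cite{BL1} treats general ovals for $L$ of order $N^{1/2}$ or larger, \cite{BL2} computes the variance in narrow strips for ellipses aligned with the coordinate axes, and \cite{HR,Wi} prove a central limit theorem for circular annuli of slowly shrinking width. As far as we know, the range between fixed $L$ and the saturation scale was open for general norms in every dimension, and for generic flat tori when $d\geq3$.

In this paper we establish Berry's prediction in the full range. The norm is fixed and arbitrary, and only the lattice is generic. Here ``almost every lattice'' means $\Lambda=g\Z^d$ for Lebesgue almost every $g\in\GL_d(\R)$.

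\begin{thm}\label{t:main}
For any $H$ as above and almost every lattice $\Lambda$,
$$\Sigma^2(L,N)\sim2L$$
whenever $N\to\infty$ and $0<L=o(N^{1-1/d})$.
\end{thm}

\begin{rem}
The exceptional set does not depend on the way $L$ varies with $N$. It is not empty in general: for the Euclidean norm and $\Lambda=\Z^d$ the levels have large multiplicities. Our results concern two point statistics only. We do not address the exponential gap law of \cite{BT} or the Gaussian law conjectured in \cite{BL1}.
\end{rem}

To describe longer windows, let $\Lambda^*$ be the dual lattice, $H^*$ the dual norm, and $\kappa(\xi)$ the curvature of $\partial\Omega$ at the point with outer normal $\xi$. Set
$$c_\xi=\frac{1}{\pi D\,\kappa(\xi)^{1/2}|\xi|^{(d+1)/2}},\qquad r=W^{-1}(E),\qquad r_L=W^{-1}(E+L).$$

\begin{thm}\label{t:sat}
For almost every lattice, whenever $N\to\infty$ and $0<L=o(N)$,
$$\Sigma^2(L,N)=\frac4N\int_N^{2N}r^{d-1}\sum_{0\neq\xi\in\Lambda^*}c_\xi^2\sin^2\big(\pi H^*(\xi)(r_L-r)\big)\,dE+o(N^{1-1/d}).$$
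\end{thm}

The right hand side is $O(N^{1-1/d})$, so the exponent $1-1/d$ in Theorem \ref{t:main} is sharp. At the other end, taking $L$ fixed extends the pair correlation theorems of Sarnak and VanderKam from the Euclidean norm to any $H$.

\begin{cor}\label{c:pair}
For almost every lattice and every $L>0$,
$$\lim_{N\to\infty}\frac1N\#\{(v,v')\in\Lambda^2:v'\neq\pm v,\ E_v\leq N,\ |E_v-E_{v'}|\leq L\}=2L.$$
\end{cor}

Our estimates also bear on the mean square of the remainder itself. In the plane, $t^{-1/2}R(t)$ has a mean square and a limiting distribution, by work of Heath-Brown \cite{HB} and Bleher \cite{Bl}. For $d\geq4$ the bound for $\int_0^TR^2$ that holds for all lattices is of order $T^{2d-3}$ \cite{ISS}. For the ball, the much smaller bound $T^d$ is known up to powers of $\log T$, for almost every rectangular lattice by Jarn\'ik (see \cite{No}) and on average over compact sets of lattices by Kelmer \cite{Ke}. We obtain an asymptotic formula, for any $\Omega$.

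\begin{cor}\label{c:ms}
For almost every lattice, the function $t^{-(d-1)/2}R(t)$ has a limiting distribution, and
$$\int_0^TR(t)^2dt\sim\frac{T^d}{d}\sum_{0\neq\xi\in\Lambda^*}c_\xi^2.$$
\end{cor}

\section{Preliminary estimates}
The fluctuations of $R(t)$ at radius $T$ and frequency $M$ can be written as a sum over pairs of vectors of size $T$ in $\Lambda$, or of size $M$ in $\Lambda^*$. Both sums have the same shape, with a phase of size $\lambda=TM$, and in one of them the vectors have size at most $\sqrt\lambda$. In this section we show that the off-diagonal part of such a sum is small in mean square over the lattice. As in \cite{Sa}, we do this by passing to the sum and difference of the two vectors and reducing to a counting problem.

\subsection{Notations}
We put $e(x)=e^{2\pi ix}$ and regard vectors as columns. We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ for $A\ll B\ll A$. Implied constants may depend on $H$, on $\epsilon$, on fixed compact sets and test functions, and on the constants implied in the hypotheses. A quantity is \emph{negligible} if it is $O_A(\lambda^{-A})$ for every $A$. A matrix with two columns is \emph{well conditioned} if both of its singular values are $\asymp1$.

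The gradient $\nabla H$ is odd and homogeneous of degree zero, and by the curvature assumption it induces a diffeomorphism of projective space. For $|z|,|z'|\asymp1$ we thus have
\begin{equation}\label{e:curv}
|\nabla H(z)\wedge\nabla H(z')|\asymp|z\wedge z'|,\qquad H(z)-z\cdot\nabla H(z')\gg|z\wedge z'|^2.
\end{equation}
The dual norm $H^*$ satisfies the same assumptions as $H$.

\subsection{The phase function}
For $0<\sigma\leq1$ and a $d\times2$ matrix $Z=(x,y)$, let $z_\pm=x\pm\sigma y$ and
$$\Phi(Z)=\frac{H(z_+)-H(z_-)}{2\sigma}.$$
With $\nu_\pm=\nabla H(z_\pm)$ we have $\nabla_x\Phi=\frac{\nu_+-\nu_-}{2\sigma}$ and $\nabla_y\Phi=\frac{\nu_++\nu_-}{2}$. We also need the $d\times d$ matrix
\begin{equation}\label{e:n}
\bn(Z)=(\nabla_x\Phi)x^t+(\nabla_y\Phi)y^t=\frac{\nu_+z_+^t-\nu_-z_-^t}{2\sigma}.
\end{equation}
Both $\Phi$ and $\bn$ are even and homogeneous of degree one. We call $Z$ \emph{regular} if $|x|$, $|y|$, $|z_\pm|$ and $|x\wedge y|$ are all $\asymp1$. Up to changing the constants, regularity is preserved by small perturbations and by multiplication by scalars of absolute value $\asymp1$.

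\begin{lem}\label{l:phase}
Suppose that $|x|,|y|,|z_\pm|\asymp1$. Uniformly in $\sigma$, the following hold.
\begin{enumerate}
\item[(a)] Each derivative of $\Phi$ is bounded, and if $|\Phi(Z)|$ is smaller than a suitable constant then $Z$ is regular.
\item[(b)] If $Z$ is regular, then $(\nabla_x\Phi,\nabla_y\Phi)$ is well conditioned and $|\bn(Z)|\asymp1$.
\item[(c)] For fixed $y$, on any line parallel to $y$, the points $x$ with $(x,y)$ regular and $|\Phi(x,y)|\leq\rho$ form a set of length $O(\rho)$.
\end{enumerate}
\end{lem}
\begin{proof}
The bounds on the derivatives are clear if $\sigma\gg1$, and for small $\sigma$ they follow from $\Phi=\frac12\int_{-1}^1y\cdot\nabla H(x+s\sigma y)ds$. If $|x\wedge y|$ is small, then $y$ is close to $sx$ for some $|s|\asymp1$. Since $|\Phi(x,sx)|=H(x)\min(|s|,\sigma^{-1})\gg1$ and $|\Phi(x,y)-\Phi(x,sx)|\leq H(y-sx)$, we get (a).

For regular $Z$ we have $|z_+\wedge z_-|\asymp\sigma$. Hence by \eqref{e:curv}
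$$|\nabla_x\Phi\wedge\nabla_y\Phi|=\frac{|\nu_+\wedge\nu_-|}{2\sigma}\asymp1,$$
which gives (b). Similarly,
$$y\cdot\nabla_x\Phi=\frac{(H(z_+)-z_+\cdot\nu_-)+(H(z_-)-z_-\cdot\nu_+)}{4\sigma^2}\gg1.$$
The regular points of a line parallel to $y$ are covered by $O(1)$ intervals on which this lower bound holds, and (c) follows.
\end{proof}

\subsection{A counting estimate}
Let $1\leq Y\leq X$, $\sigma=Y/X$ and $P\geq1$, and fix a regular $Z$. Consider the pairs of well conditioned $2\times2$ matrices
$$p=(u/X,v/Y),\qquad p'=(u'/X,v'/Y),\qquad u,v,u',v'\in\Z^2,$$
for which $Z'=Zp^{-1}p'$ is regular and $|\Phi(Z')|\ll P/(XY)$. Let $\cN(Z)$ be the number of such pairs, and let $\cN_\delta(Z)$ be the number of those that also satisfy $|\bn(Z)\wedge\bn(Z')|\ll\delta$, the matrices being viewed as vectors in $\R^{d^2}$.

\begin{lem}\label{l:count}
We have $\cN(Z)\ll PX^\epsilon(XY)^3$. Moreover, if $P/(XY)\leq\delta\leq1$, then
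$$\cN_\delta(Z)\ll PX^\epsilon(XY)^3\Big(\frac{\delta}{\sigma^2}+\frac1{\delta Y^2}\Big).$$
\end{lem}
\begin{proof}
Up to sign, the minors of the $2\times4$ matrix $B=(u,v,u',v')$ are $m=\det(u,v)$ and $m'=\det(u',v')$, both of absolute value $\asymp XY$, and
\begin{align*}
k_1&=\det(u',v)\ll XY,& k_2&=\det(u,u')\ll X^2,\\
k_3&=\det(v',v)\ll Y^2,& k_4&=\det(u,v')\ll XY.
\end{align*}
Let $q\ll XY$ be the greatest common divisor of all six. We claim that $q$ and $k=(k_1,\ldots,k_4)$ determine $B$ up to $O(qX^\epsilon)$ choices. Indeed, $mm'=k_1k_4-k_2k_3$ is nonzero, so there are $O(X^\epsilon)$ choices for $m,m'$. The minors determine the row space $V$ of $B$. The rows generate a sublattice of index $q$ in $V\cap\Z^4$, and there are $O(q^{1+\epsilon})$ of these. Finally, two matrices $B_1,B_2$ with the same row lattice satisfy $B_2=UB_1$ with $U\in\GL_2(\Z)$, and $U=p_2p_1^{-1}$ is bounded. This proves the claim.

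It remains to count the vectors $k\in q\Z^4$. By Cramer's rule, the matrix $\tilde Z=\frac{m}{XY}Z'$ has columns
$$\tilde x=\frac{k_1}{XY}x+\frac{k_2}{X^2}y,\qquad\tilde y=\frac{k_3}{Y^2}x+\frac{k_4}{XY}y,$$
which lie in the plane $\Pi$ spanned by $x$ and $y$. By homogeneity, $\tilde Z$ satisfies the same conditions as $Z'$.

Fix $k_3,k_4$ and a disc in $\Pi$ of radius $\rho\gg q/(XY)$. The possible $\tilde x$ lie on a grid whose cells have area $\asymp q^2/(X^3Y)$ and diameter $O(q/(XY))$. Attach to each admissible $\tilde x$ in the disc its cell, shrunk by a small constant factor. On these disjoint cells $(\cdot,\tilde y)$ is regular and $|\Phi(\cdot,\tilde y)|\ll Pq/(XY)$, so by Lemma \ref{l:phase}(c) their total area is $O(\rho Pq/(XY))$. The number of admissible $(k_1,k_2)$ with $\tilde x$ in the disc is therefore
\begin{equation}\label{e:disc}
O(\rho PX^2/q).
\end{equation}
Taking $\rho\asymp1$, we see that a given $q$ contributes to $\cN(Z)$ at most
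\begin{equation}\label{e:q}
\ll qX^\epsilon\Big(1+\frac{Y^2}q\Big)\frac{XY}{q}\cdot\frac{PX^2}{q}=PX^{3+\epsilon}Y\Big(\frac1q+\frac{Y^2}{q^2}\Big).
\end{equation}
Summing over $q$ gives the first bound.

For the second we may assume that $\delta$ is small. By \eqref{e:q}, the terms with $q>\delta Y^2$ contribute $O(PX^{3+\epsilon}Y/\delta)$. To treat the rest, let $a\in\Pi$ be a unit vector orthogonal to $\tilde z_+$. Then $|\tilde z_-\cdot a|\asymp\sigma$, so by \eqref{e:n} the vector $\bn(\tilde Z)a$ is a multiple of $\nabla H(\tilde z_-)$ of length $\asymp1$. The additional condition says that $\bn(\tilde Z)=s\,\bn(Z)+O(\delta)$ with $|s|\asymp1$. Hence $\nabla H(\tilde z_-)$ makes an angle $O(\delta)$ with the line spanned by $\bn(Z)a$, and $|\bn(Z)a|\asymp1$. Also $H(\tilde z_-)=H(\tilde z_+)+O(\delta)$.

It follows from \eqref{e:curv} that knowing $\tilde z_+$ to within $\delta$ determines $\pm\tilde z_-$ to within $O(\delta)$. Since $\tilde y=(\tilde z_+-\tilde z_-)/(2\sigma)$, the admissible $(\tilde x,\tilde y)$ are covered by $O(\delta^{-2}\sigma^{-2})$ products of two discs of radius $\delta$. For $q\leq\delta Y^2$, by \eqref{e:disc}, each of these accounts for
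$$\ll\frac{\delta Y^2}{q}\cdot\frac{\delta XY}{q}\cdot\frac{\delta PX^2}{q}$$
vectors $k$. Multiplying by $qX^\epsilon\delta^{-2}\sigma^{-2}$ and summing over $q$ completes the proof.
\end{proof}

\subsection{Oscillatory sums}
Let $b(z,z',\tau)$ be a smooth function supported in a fixed compact subset of $(\R^d\setminus\{0\})^2\times(0,\infty)$. It may depend on parameters other than $g$, provided each of its derivatives is bounded uniformly. For $g\in\GL_d(\R)$ define
\begin{equation}\label{e:V}
V(g)=\sum_{\substack{n,n'\in\Z^d\\n'\neq\pm n}}\int b\big(\tfrac{gn}X,\tfrac{gn'}X,\tau\big)\,e\Big(\lambda\tau\big(H(\tfrac{gn}X)-H(\tfrac{gn'}X)\big)\Big)d\tau.
\end{equation}
The omitted terms $n'=\pm n$ are $O(X^d)$ in number. The following estimate shows that $V$ is typically smaller than this.

\begin{prop}\label{p:key}
For any compact set $\cC\subset\GL_d(\R)$, any $X\geq1$ and any $\lambda\geq X^2$,
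$$\int_\cC|V(g)|^2dg\ll X^{2d}\lambda^{-1/11},$$
where $dg$ is Lebesgue measure on $d\times d$ matrices.
\end{prop}
\begin{proof}
We may assume that $\lambda$ is large. Fix a nonnegative $\omega\in C_c^\infty(\GL_d(\R))$ with $\omega\geq1$ on $\cC$, and let $g$ lie in its support. All the sums below have $\lambda^{O(1)}$ terms, so negligible terms can be discarded.

Put $u=n+n'$ and $v=n-n'$. These are nonzero integer vectors, and one of them has size $\asymp X$. Use a smooth dyadic partition of unity in $|gu|$ and $|gv|$, and replace $n'$ by $-n'$ when $u$ is the shorter vector. This splits $V$ into $O(\log\lambda)$ sums
$$V_Y(g)=\sum_pK(gp),\qquad K(Z)=\int b_Y(Z,\tau)e(\mu\tau\Phi(Z))d\tau.$$
Here $1\leq Y\leq X$, $\sigma=Y/X$, $\mu=\sigma\lambda$, and $p=(u/X,v/Y)$ runs over $u\equiv v\pmod2$. The amplitude $b_Y$ has bounded derivatives and is supported where $|x|,|y|,|z_\pm|,\tau\asymp1$. Note that
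$$\mu\geq XY\qquad\text{and}\qquad\mu\geq\lambda^{1/2}.$$
Set $P=\lambda^\epsilon$. Integration by parts in $\tau$ shows that $K(Z)$ is negligible unless $|\Phi(Z)|\leq P/\mu$. By Lemma \ref{l:phase}(a) we may therefore insert a fixed smooth cutoff in $\Phi$ and assume that $b_Y$ is supported on regular $Z$. Only well conditioned $p$ then occur, and we need to bound the sum over $p,p'$ of
$$I(p,p')=\int\omega(g)K(gp)\overline{K(gp')}\,dg.$$

We first show that $p$ and $p'$ must span almost the same plane. Let $a$ be a unit vector orthogonal to the columns of $p$, and write $a^tp'=\theta(s_1,s_2)$ with $\theta\geq0$ and $s_1^2+s_2^2=1$. For $w\in\R^d$, replacing $g$ by $g+wa^t$ fixes $gp$ and adds $\theta(s_1w,s_2w)$ to $gp'$. As a function of $w$, the phase of $K(gp')$ has gradient
$$\mu\tau\theta(s_1\nabla_x\Phi+s_2\nabla_y\Phi).$$
This has size $\asymp\mu\theta$ by Lemma \ref{l:phase}(b), and the higher derivatives are $O(\mu\theta)$. Integrating over $w$ first, we see that $I(p,p')$ is negligible unless $\theta\leq P/\mu$ for every such $a$.

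Now choose two rows in which $p$ has a well conditioned $2\times2$ submatrix $p_0$, and let $p_0'$ be the corresponding submatrix of $p'$. There are $O(1)$ choices of rows, and we fix one. The remaining pairs satisfy
\begin{equation}\label{e:plane}
p'=p\,p_0^{-1}p_0'+O(P/\mu),
\end{equation}
and in particular $p_0'$ is well conditioned. (For $d=2$ this is automatic.) Given $p_0$ and $p_0'$, there are $O((XY)^{d-2})$ choices for $p$. Since $\mu\geq X$, there are then $O(P^{2d})$ choices for $p'$.

Make the substitution $Z=gp$. The image of $\omega(g)dg$ has bounded density, and up to a negligible error the integrand vanishes unless $Z$ is regular and $|\Phi(Z)|\leq P/\mu$. By Lemma \ref{l:phase}(c) these $Z$ form a set of measure $O(P/\mu)$. By \eqref{e:plane}, the matrix $Z'=Zp_0^{-1}p_0'$ must also be regular, with $|\Phi(Z')|\ll P/\mu\leq P/(XY)$. Summing over $p_0,p_0'$ inside the integral and using Lemma \ref{l:count}, we get
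\begin{equation}\label{e:first}
\sum_{p,p'}|I(p,p')|\ll\lambda^{O(\epsilon)}\frac{(XY)^{d-2}}{\mu}(XY)^3=\lambda^{O(\epsilon)}X^{2d}\,\sigma^d\frac{X^2}{\lambda}.
\end{equation}
This is $O(X^{2d}\lambda^{-1/10+O(\epsilon)})$ unless
\begin{equation}\label{e:crit}
\sigma\geq\lambda^{-1/10}\qquad\text{and}\qquad X^2\geq\lambda^{9/10}.
\end{equation}

In the range \eqref{e:crit} we use the oscillation in all the entries of $g$. Let $G$ and $G'$ be the gradients of $\Phi(gp)$ and $\Phi(gp')$ with respect to $g$. Then $G=\bn(gp)(g^t)^{-1}$ and $G'=\bn(gp')(g^t)^{-1}$, and both have size $\asymp1$. Take $\delta=\lambda^{-1/3}$ and a smooth compactly supported $\chi$ equal to one near the origin, and split $I(p,p')$ using $\chi(\delta^{-1}G\wedge G')$.

On the support of $1-\chi(\delta^{-1}G\wedge G')$ we have $|\tau G-\tau'G'|\gg\delta$ for all $\tau,\tau'\asymp1$. Each integration by parts in $g$ gains a factor $\mu\delta^2\geq\lambda^{7/30}$, so this part is negligible. In the other part the cutoff does not involve $\tau$ or $\tau'$, so the factors $K(gp)$ and $K(gp')$ are unchanged, and in addition $|\bn(Z)\wedge\bn(Z')|\ll\delta$. Since $P/(XY)\leq\delta$, we can repeat the proof of \eqref{e:first} with $\cN_\delta(Z)$ in place of $\cN(Z)$. This gains a factor
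$$\frac\delta{\sigma^2}+\frac1{\delta Y^2}\leq\lambda^{-2/15}+\lambda^{-11/30}.$$
Thus $\int\omega|V_Y|^2dg\ll X^{2d}\lambda^{-1/10+O(\epsilon)}$ in all cases, and the proposition follows.
\end{proof}

\begin{rem}
The reduction to pairs spanning almost the same plane is a local counterpart of the decomposition by rank in Rogers' formula \cite{Ro}. Its mechanism is an average over shears, a device used for the remainder in a ball in \cite{Ke}.
\end{rem}

\subsection{Windows of variable length}
A window of fixed length in $E$ has slowly varying length in $t$. The next lemma will allow us to freeze this length.

\begin{lem}\label{l:window}
Let $I,J$ be intervals, and suppose that $\int_J|R(t+s)-R(t)|^2dt\leq B$ for all $|s|\leq h$. Let $\varphi_1,\varphi_2:I\to J$ satisfy $|\varphi_1-\varphi_2|\leq h$, and suppose that $|\varphi_i^{-1}(A)|\leq2|A|$ for all Borel sets $A$. Then
$$\int_I|R(\varphi_1(t))-R(\varphi_2(t))|^2dt\leq16B.$$
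\end{lem}
\begin{proof}
Compare both values with $R(t')$, and average over $t'$ in an interval of length $h$ containing $\varphi_1(t)$ and $\varphi_2(t)$. This gives
$$|R(\varphi_1)-R(\varphi_2)|^2\leq\frac2h\sum_{i=1}^2\int_{-h}^h|R(\varphi_i+s)-R(\varphi_i)|^2ds,$$
and it remains to integrate over $I$.
\end{proof}

\section{The form factor}
From now on the implied constants may depend on $\Lambda$. We first recall the stationary phase expansions for a convex body \cite[\S7.7]{Ho}. Let $m$ be the measure on $\partial\Omega$ for which $dz=t^{d-1}dt\,dm(\zeta)$ when $z=t\zeta$. For $|\xi|\geq1$,
\begin{equation}\label{e:sp}
\int_{\partial\Omega}e(-\xi\cdot\zeta)dm(\zeta)=\beta(\xi)e(-H^*(\xi))+\overline{\beta(\xi)}e(H^*(\xi)).
\end{equation}
Here $\beta$ is an even classical symbol of order $-\frac{d-1}2$, that is, it has an asymptotic expansion in smooth homogeneous terms that can be differentiated. Its leading term $\beta_0$ satisfies
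$$|\beta_0(\xi)|=\kappa(\xi)^{-1/2}H^*(\xi)|\xi|^{-(d+1)/2}.$$
The Fourier transform of the indicator function of $\Omega$ has an expansion of the same form, with leading term
\begin{equation}\label{e:sp2}
Dc_\xi\cos\big(2\pi H^*(\xi)-\tfrac{(d+1)\pi}4\big).
\end{equation}

Fix a countable set $\cF\subset C_c^\infty(0,\infty)$ of nonnegative functions which contains, for all rationals $0<a_1<a_2<a_3<a_4$, a function $f$ with $1_{[a_2,a_3]}\leq f\leq1_{[a_1,a_4]}$. For $f\in\cF$ and $T$ a power of $2$, let
$$S_T(\tau)=\int f(t/T)e(\tau t)\,dR(t).$$
The function $|S_T|^2$ is the spectral form factor. We show that on average it takes its Poisson value at all large frequencies.

\begin{prop}\label{p:form}
For almost every lattice the following holds for all $f\in\cF$. As $T\to\infty$ through powers of $2$ and $M\to\infty$, with no relation between them, we have the vague convergence of measures on $(0,\infty)$
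\begin{equation}\label{e:form}
T^{-d}|S_T(M\tau)|^2d\tau\longrightarrow\Big(2\int f^2dW\Big)d\tau.
\end{equation}
Moreover, for all large $T$ and all $M\geq1$,
\begin{equation}\label{e:formbound}
\int_0^M|S_T(\tau)|^2d\tau\ll MT^d.
\end{equation}
\end{prop}
\begin{proof}
Since the measures are positive, it suffices to test \eqref{e:form} against $w\in\cF$. We may also take $M$ to be a power of $2$, as the general case follows by rescaling $\tau$ by a factor in $[1,2]$. Put $\lambda=TM$ and
$$\mathcal K=T^{-d}\int w(\tau)|S_T(M\tau)|^2d\tau.$$

Suppose first that $M\geq T$. The contribution of $dW$ to $S_T(M\tau)$ is negligible, so up to a negligible error
$$\mathcal K=\frac1{T^d}\sum_{v,v'\in\Lambda}f(H(\tfrac vT))f(H(\tfrac{v'}T))\int w(\tau)e\Big(\lambda\tau\big(H(\tfrac vT)-H(\tfrac{v'}T)\big)\Big)d\tau.$$
The terms $v'=\pm v$ form a Riemann sum tending to $2\int f^2dW\int w$. The other terms give $X^{-d}V(g)$, with $V$ as in \eqref{e:V} and $X=T\leq\sqrt\lambda$. By Proposition \ref{p:key}, the sum of $\int_\cC|X^{-d}V|^2dg$ over all dyadic $M\geq T\geq1$ converges. Hence $X^{-d}V(g)\to0$ for almost every $g$.

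Suppose next that $M<T$. We apply Poisson summation, in which the zero frequency cancels the contribution of $dW$, and insert \eqref{e:sp}. For $\tau$ in the support of $w$, integration by parts in $t$ shows that the second term of \eqref{e:sp} contributes a negligible amount. So do the $\xi$ for which $H^*(\xi)/M$ is outside a fixed neighborhood of that support. Let $\chi\in C_c^\infty(0,\infty)$ equal one on this neighborhood. Up to a negligible error,
$$S_T(M\tau)=\frac{T^d}{D\lambda^{(d-1)/2}}\sum_{z\in M^{-1}\Lambda^*}\int A(z,t)e\big(\lambda t(\tau-H^*(z))\big)dt,$$
where
$$A(z,t)=\chi(H^*(z))f(t)t^{d-1}\lambda^{(d-1)/2}\beta(\lambda tz)$$
has fixed compact support and uniformly bounded derivatives. Expand the square with variables $(z,t)$ and $(z',t')$, substitute $t=t'+s/\lambda$, and integrate over $\tau$. With $\hat w(s)=\int w(\tau)e(s\tau)d\tau$ we get, again up to a negligible error,
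$$\mathcal K=\frac1{D^2M^d}\sum_{z,z'\in M^{-1}\Lambda^*}\int b(z',z,t')e\big(\lambda t'(H^*(z')-H^*(z))\big)dt',$$
where
$$b(z',z,t')=\overline{A(z',t')}\int A(z,t'+s/\lambda)\hat w(s)e(-sH^*(z))ds.$$
This amplitude also has fixed compact support and uniformly bounded derivatives. The terms $z'\neq\pm z$ thus form a sum \eqref{e:V} for the norm $H^*$ and the matrix $(g^t)^{-1}$, with $X=M\leq\sqrt\lambda$. As before, their contribution tends to zero for almost every $g$.

For $z'=\pm z$, Fourier inversion gives
$$b(z',z,t)=f(t)^2t^{d-1}|\beta_0(z)|^2w(H^*(z))+O(\lambda^{-1}).$$
Since $\Lambda^*$ has covolume $1/D$, the contribution of these terms tends to
$$\frac2D\int f(t)^2t^{d-1}dt\int_{\R^d}|\beta_0(z)|^2w(H^*(z))dz.$$
In polar coordinates the last integral equals
$$\int w\cdot\int_{S^{d-1}}\frac{H^*(\zeta)}{\kappa(\zeta)}d\zeta=d\vol(\Omega)\int w.$$
So the limit is again $2\int f^2dW\int w$, which proves \eqref{e:form}.

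By \eqref{e:form} there is $M_0$ such that $\int_M^{2M}|S_T|^2\ll MT^d$ for all $M,T\geq M_0$. For $0\leq\tau\leq M_0$, Poisson summation, \eqref{e:sp} and integration by parts give
$$S_T(\tau)\ll T^{(d+1)/2}\sum_{0\neq\xi\in\Lambda^*}\big(1+T|\tau-H^*(\xi)|\big)^{-d-1}.$$
Hence $\int_0^{M_0}|S_T|^2\ll T^d$, and \eqref{e:formbound} follows.
\end{proof}

Call a lattice \emph{generic} if it satisfies Proposition \ref{p:form}, and if $H^*(\xi)=H^*(\xi')$ with $\xi,\xi'\in\Lambda^*$ only when $\xi'=\pm\xi$. The second condition is automatic for parallel vectors, and it excludes a null set of $g$ for each independent pair. So almost every lattice is generic. For such lattices we can now evaluate the variance in shells of constant width.

\begin{prop}\label{p:var}
Let $\Lambda$ be generic and fix $0<a_1<a_2$. For large $T$ and $|h|\leq1$,
\begin{equation}\label{e:varbound}
\int_{a_1T}^{a_2T}|R(t+h)-R(t)|^2dt\ll|h|T^d.
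\end{equation}
Moreover, as $T\to\infty$ and $h\to0^+$,
\begin{equation}\label{e:var}
\int_{a_1T}^{a_2T}|R(t+h)-R(t)|^2dt\sim2h\big(W(a_2T)-W(a_1T)\big).
\end{equation}
\end{prop}
\begin{proof}
We may take $h>0$. Since $a_1,a_2$ are arbitrary and the integrand is nonnegative, we may also take $T$ to be a power of $2$. For $f\in\cF$ let $U(t)=\int_{(t,t+h]}f(s/T)dR(s)$. By Plancherel's theorem,
$$\int|U(t)|^2dt=2h\int_0^\infty|S_T(\tau/h)|^2\frac{\sin^2(\pi\tau)}{\pi^2\tau^2}d\tau.$$
By \eqref{e:formbound} this is $O(hT^d)$. Choosing $f$ equal to one near $[a_1,a_2]$ gives \eqref{e:varbound}.

The same bound shows that the ranges $\tau<\epsilon$ and $\tau>1/\epsilon$ contribute $O((\epsilon+h)hT^d)$. We apply \eqref{e:form} with $M=1/h$ in the remaining range and let $\epsilon\to0$. Since $\int_0^\infty\frac{\sin^2(\pi\tau)}{\pi^2\tau^2}d\tau=\frac12$, we get
$$\int|U(t)|^2dt\sim2hT^d\int f^2dW.$$
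Next, integration by parts gives
$$U(t)=f(\tfrac tT)\big(R(t+h)-R(t)\big)+\frac1T\int_0^hf'(\tfrac{t+s}T)\big(R(t+h)-R(t+s)\big)ds.$$
By \eqref{e:varbound}, the last term has squared $L^2$ norm $O(h^3T^{d-2})$. Therefore
$$\int f(\tfrac tT)^2|R(t+h)-R(t)|^2dt\sim2hT^d\int f^2dW.$$
Approximating $1_{[a_1,a_2]}$ from above and below by functions in $\cF$ gives \eqref{e:var}.
\end{proof}

\section{Proof of main results}
Throughout this section $\Lambda$ is a generic lattice.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $T=W^{-1}(N)$, $I=[T,2^{1/d}T]$ and $\varphi(t)=W^{-1}(W(t)+L)$. Substituting $E=W(t)$ gives
$$N\Sigma^2(L,N)=\int_I|R(\varphi(t))-R(t)|^2W'(t)dt.$$
Since $W'(T)\asymp N^{1-1/d}$, our assumption says that $h=L/W'(T)$ tends to zero. Uniformly on $I$ we have $\varphi'\to1$ and $\varphi(t)-t\sim L/W'(t)$.

Fix a large integer $k$ and divide $I$ into $k$ equal intervals $[t_j,t_{j+1})$. On the $j$th of these put $\varphi_k(t)=t+L/W'(t_j)$. For large $N$ the piecewise translation $\varphi_k$ is at most two to one, and $|\varphi-\varphi_k|\ll h/k$. By Lemma \ref{l:window} and \eqref{e:varbound},
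$$\int_I|R(\varphi(t))-R(\varphi_k(t))|^2W'(t)dt\ll W'(T)\frac hkT^d\ll\frac{NL}k,$$
with a constant independent of $k$. On each interval $W'(t)=(1+O(1/k))W'(t_j)$, so \eqref{e:var} gives
\begin{align*}
\int_I|R(\varphi_k(t))-R(t)|^2W'(t)dt&=\big(1+O(\tfrac1k)+o(1)\big)\sum_j2L\big(W(t_{j+1})-W(t_j)\big)\\
&=\big(1+O(\tfrac1k)+o(1)\big)2LN.
\end{align*}
The theorem follows from the triangle inequality in $L^2$, on letting $N\to\infty$ and then $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sat}]
As in \cite{HB,Bl}, we approximate the remainder in mean square using the trigonometric polynomials
$$F_M(t)=\sum_{\substack{\xi\in\Lambda^*\\0<|\xi|\leq M}}c_\xi\cos\big(2\pi H^*(\xi)t-\tfrac{(d+1)\pi}4\big).$$
We claim that
\begin{equation}\label{e:B2}
\limsup_{T\to\infty}\frac1{T^d}\int_T^{2T}\big|R(t)-t^{(d-1)/2}F_M(t)\big|^2dt\ll\frac1M.
\end{equation}
Let $\psi\in C_c^\infty(-1,1)$ be even and nonnegative with integral one, and put $R_\epsilon(t)=\int R(t+\epsilon s)\psi(s)ds$. By \eqref{e:varbound} we have $\int_T^{2T}|R-R_\epsilon|^2\ll\epsilon T^d$. On the other hand, Poisson summation, the expansion with leading term \eqref{e:sp2}, and integration by parts in $s$ give
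$$t^{-(d-1)/2}R_\epsilon(t)=\sum_{0\neq\xi\in\Lambda^*}\hat\psi(\epsilon H^*(\xi))\,c_\xi\cos\big(2\pi H^*(\xi)t-\tfrac{(d+1)\pi}4\big)+O_\epsilon(t^{-1}).$$
This series converges absolutely, and its frequencies coincide only for $\pm\xi$. Its difference from $F_M$ therefore has mean square
$$\sum_{\xi\neq0}c_\xi^2\big|\hat\psi(\epsilon H^*(\xi))-1_{|\xi|\leq M}\big|^2.$$
As $\epsilon\to0$ this tends to $\sum_{|\xi|>M}c_\xi^2\ll1/M$, which proves \eqref{e:B2}.

Now $\Sigma^2(L,N)$ is the average of $|R(r_L)-R(r)|^2$ over $E\in[N,2N]$. Here $r^{d-1}\asymp N^{1-1/d}$, and $r_L/r\to1$ since $L=o(N)$. By \eqref{e:B2} and the Cauchy--Schwarz inequality, we may replace the integrand by $r^{d-1}|F_M(r_L)-F_M(r)|^2$ at a cost of $(O(M^{-1/2})+o(1))N^{1-1/d}$. We have
$$F_M(r_L)-F_M(r)=-2\sum_{0<|\xi|\leq M}c_\xi\sin\big(\pi H^*(\xi)(r_L-r)\big)\sin\big(\pi H^*(\xi)(r_L+r)-\tfrac{(d+1)\pi}4\big).$$
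Square this, expand into exponentials, and use $r$ as the variable of integration. The derivative $dr_L/dr=(r/r_L)^{d-1}$ is monotone and tends to $1$ uniformly. In the terms with $\xi'\neq\pm\xi$, every phase thus has a monotone derivative bounded away from zero, and these terms contribute $o(N^{1-1/d})$. For the same reason, in the terms with $\xi'=\pm\xi$ the square of the second sine may be replaced by $\frac12$. What remains is the stated main term, restricted to $|\xi|\leq M$. Letting $M\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pair}]
Fix $L$ and let $n(E)=\#\{v:E<E_v\leq E+L\}$. Then $\int_{-L}^Nn\sim LN$, so summing Theorem \ref{t:main} over dyadic ranges gives $\int_{-L}^Nn^2\sim(L^2+2L)N$. Moreover,
$$\int_{-L}^{N-L}n(E)^2dE\leq\sum_{E_v\leq N}\sum_{v'}\big(L-|E_v-E_{v'}|\big)_+\leq\int_{-L}^Nn(E)^2dE.$$
The terms $v'=\pm v$ contribute $(2L+o(1))N$ to the middle sum. If $G_N(L)$ denotes the expression under the limit in the corollary, we deduce that $\int_0^LG_N(s)ds\to L^2$ for every $L$. Since each $G_N$ is nondecreasing, $G_N(L)\to2L$.
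\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ms}]
The trigonometric polynomial $F_M$ has mean square $\sum_{0<|\xi|\leq M}c_\xi^2$, and it has a limiting distribution by the Kronecker--Weyl theorem. Summing \eqref{e:B2} over dyadic ranges shows that $t^{-(d-1)/2}R(t)$ is the limit of the $F_M$ in mean square. Hence it has a limiting distribution as well, and its mean square is $\sum_{\xi\neq0}c_\xi^2$. The asymptotic formula follows by partial integration.
\end{proof}

\begin{thebibliography}{KMW}
\bibitem[Be]{Be} M. V. Berry, \emph{Semiclassical theory of spectral rigidity}, Proc. Roy. Soc. London A \textbf{400} (1985), 229--251.
\bibitem[BT]{BT} M. V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London A \textbf{356} (1977), 375--394.
\bibitem[Bl]{Bl} P. M. Bleher, \emph{On the distribution of the number of lattice points inside a family of convex ovals}, Duke Math. J. \textbf{67} (1992), 461--481.
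\bibitem[BL1]{BL1} P. M. Bleher and J. L. Lebowitz, \emph{Energy-level statistics of model quantum systems: universality and scaling in a lattice-point problem}, J. Stat. Phys. \textbf{74} (1994), 167--217.
\bibitem[BL2]{BL2} P. M. Bleher and J. L. Lebowitz, \emph{Variance of number of lattice points in random narrow elliptic strip}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{31} (1995), 27--58.
\bibitem[CCG]{CCG} G. Casati, B. V. Chirikov and I. Guarneri, \emph{Energy-level statistics of integrable quantum systems}, Phys. Rev. Lett. \textbf{54} (1985), 1350--1353.
\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori}, Ann. of Math. \textbf{161} (2005), 679--725.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The distribution and moments of the error term in the Dirichlet divisor problem}, Acta Arith. \textbf{60} (1992), 389--415.
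\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem[HR]{HR} C. P. Hughes and Z. Rudnick, \emph{On the distribution of lattice points in thin annuli}, Int. Math. Res. Not. (2004), 637--658.
\bibitem[ISS]{ISS} A. Iosevich, E. Sawyer and A. Seeger, \emph{Mean square discrepancy bounds for the number of lattice points in large convex bodies}, J. Anal. Math. \textbf{87} (2002), 209--230.
\bibitem[Ke]{Ke} D. Kelmer, \emph{On the mean square of the remainder for the Euclidean lattice point counting problem}, arXiv preprint, 2015.
\bibitem[KMW]{KMW} W. Kim, J. Marklof and M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori}, arXiv:2601.03209.
\bibitem[LMW]{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Quantitative equidistribution and the local statistics of the spectrum of a flat torus}, arXiv:2305.18261.
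\bibitem[Ma]{Ma} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. \textbf{158} (2003), 419--471.
\bibitem[No]{No} B. Nov\'ak, \emph{Vojt\v ech Jarn\'ik's work in lattice point theory}, in Life and work of Vojt\v ech Jarn\'ik, Prague, 1999, 67--82.
\bibitem[Ro]{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955), 249--287.
\bibitem[Sa]{Sa} P. Sarnak, \emph{Values at integers of binary quadratic forms}, in Harmonic analysis and number theory (Montreal, 1996), CMS Conf. Proc. \textbf{21}, 1997, 181--203.
\bibitem[V1]{V1} J. M. VanderKam, \emph{Pair correlation of four-dimensional flat tori}, Duke Math. J. \textbf{97} (1999), 413--438.
\bibitem[V2]{V2} J. M. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. \textbf{210} (2000), 203--223.
\bibitem[Wi]{Wi} I. Wigman, \emph{Statistics of lattice points in thin annuli for generic lattices}, Doc. Math. \textbf{11} (2006), 1--23.
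\end{thebibliography}

\end{document}
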